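# Dimensions of the simple modules of $\mathfrak{gl}_N$ in every prime characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a formula for the dimension of every simple module of the Lie algebra $\mathfrak{gl}_N$ over an algebraically closed field of characteristic $p$. There is no restriction on $p$, on $N$, or on the $p$-character. We also compute the Gelfand–Tsetlin characters of all simple modules of the restricted truncated shifted Yangians, that is, of the restricted finite $W$-algebras of type A. The coefficients come from parity sheaves on the stack of vector bundles on the weighted projective line $\mathbb P(1,p)$. We express them through affine $p$-Kazhdan–Lusztig polynomials.

## 1. Introduction

### 1.1 The problem and earlier results

Let $k$ be algebraically closed of characteristic $p>0$, and let $\mathfrak g=\mathfrak{gl}_N(k)$. Every simple $\mathfrak g$-module is a module over a reduced enveloping algebra $U_\chi(\mathfrak g)$ with $\chi\in\mathfrak g^*$. By work of Kac–Weisfeiler and Friedlander–Parshall, finding their dimensions reduces to the case of nilpotent $\chi$. If $\chi$ has Jordan type $\lambda$, the simple modules are counted by the fillings of $\lambda$ with elements of $\mathbb F_p$, up to permutations within rows. See [GT1, §§1–2] for both facts.

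The best previous results on their dimensions are as follows.

* **Very large $p$.** Bezrukavnikov and Mirković [BM] proved Lusztig's conjectures on the simple modules. Bezrukavnikov and Losev [BL] obtained dimension formulas in terms of Kazhdan–Lusztig polynomials. Both results require $p\gg0$. By Williamson [W], such formulas fail for some primes exponentially large in $N$, already for $\chi=0$.
* **$\chi=0$ and all $p$.** The characters are determined by $p$-Kazhdan–Lusztig polynomials, by Riche–Williamson [RW] and Sobaje [So].
* **Special cases with $\chi\ne0$.** These include the subregular orbit [J], Jordan type $(l,l)$ [CHT], and the modules of minimal dimension [GT1].

To my knowledge, no formula was known for general $\chi$ outside the range $p\gg0$.

This is also a question about Yangians. By Premet [P] and Goodwin–Topley [GT2], building on [BK, BT], $U_\chi(\mathfrak g)$ is Morita equivalent to a restricted truncated shifted Yangian. Brundan and Ivanov [BI] show that Drinfeld's homomorphism to the degenerate affine Schur algebra factors through the restricted Yangian, and they leave the representation theory in characteristic $p$ open. Finite-dimensional simple modules of restricted Yangians are classified in [CHH].

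We solve the dimension problem for all $p$ and all $\chi$, by computing the characters on the Yangian side.

### 1.2 Statement

Fix $\lambda=(0<\lambda_1\le\dots\le\lambda_n)$. Put $N_i=\lambda_1+\dots+\lambda_i$ and $N=N_n$. *Row $i$* is the set $I_i=\{N_{i-1}+1,\dots,N_i\}$, and $\operatorname{row}(s)=i$ for $s\in I_i$. Put $\nu=\sum_{i<j}\lambda_i$. A nilpotent $\chi$ of type $\lambda$ has orbit of dimension $2d_\chi$, where $d_\chi=\binom N2-\nu$.

**The modules.** Let $W$ be the truncated shifted Yangian of shape $\lambda$. Its generators are $\mathsf D_i^{(r)},\mathsf F_i^{(r)}$ for $r\ge1$, and $\mathsf E_i^{(r)}$ for $r>\lambda_{i+1}-\lambda_i$. For the relations see [FMO, §2] and [GT2]. Define $\mathsf P_i(u)$ by
$$(-1)^{N_i}\mathsf P_i(-u)=\prod_{j\le i}(u-j+1)^{\lambda_j}\mathsf D_j(u-j+1).$$
For $\bar A\in\mathbb F_p^N$, let $L(\bar A)$ be the simple highest weight $W_k$-module on whose highest vector $\mathsf P_i(u)$ acts by $\prod_{s\le N_i}(u-\bar A_s)$. It is graded by *depth* $d\in\mathbb N^{n-1}$, where $\mathsf F_i^{(r)}$ raises $d_i$ by one.

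For $\mathbf d=(d_{ic})\in\mathbb Z^{\{1,\dots,n-1\}\times\mathbb F_p}$, the *Gelfand–Tsetlin weight space* $L(\bar A)_{\mathbf d}$ consists of the vectors of depth $d_i=\sum_c d_{ic}$ on which each $\mathsf P_i(u)$, $i<n$, has generalized eigenvalue
$$\prod_{s\le N_i}(u-\bar A_s)\prod_{c\in\mathbb F_p}\Big(\frac{u-c+1}{u-c}\Big)^{d_{ic}}.$$
The depth and these eigenvalues determine $\mathbf d$.

Let $\mathbf L_\chi(\bar A)$ be the $U_\chi(\mathfrak g)$-module that corresponds to $L(\bar A)$ under Premet's equivalence. It has dimension $p^{d_\chi}\dim L(\bar A)$. Every simple $U_\chi(\mathfrak g)$-module is of this form (Proposition 2.3).

**Restricted lifts.** Call $A\in\mathbb Z^N$ *restricted* if it satisfies two conditions.

* (R1) Entries in the same row differ by at most $p$.
* (R2) For each $i<n$ there is an injection $I_i\to I_{i+1}$, $s\mapsto s^+$, with $A_s>A_{s^+}$, such that the integer intervals $(A_{s^+}+1,\,A_s]$, $s\in I_i$, together miss some residue class mod $p$.

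Every $\bar A$ has a restricted lift (Lemma 2.1).

**The coefficients.** Let $\mathbb P(1,p)$ be the complex weighted projective line with coordinates $t,w$ of degrees $1,p$. Every rank $N$ bundle on it has the form $\mathcal O_b=\bigoplus_s\mathcal O(b_s)$, with $b\in\mathbb Z^N$ unique up to order. Write $b\preceq a$ if $\mathcal O_a$ lies in the closure of $\mathcal O_b$ in the stack of bundles. For given $a$ there are finitely many such $b$.

Let $\mathcal E_b$ be the indecomposable parity sheaf [JMW], with coefficients in $k$, whose support is the closure of $\mathcal O_b$. Put
$$m_{ab}=\dim H^*\big((\mathcal E_b)_{\mathcal O_a}\big),\qquad (q_{ab})=(m_{ab})^{-1}.$$
Both matrices are unitriangular for $\preceq$.

For $c\in\mathbb F_p$, let $\mathcal S_c=\mathcal O(c)/t\,\mathcal O(c-1)$. These are the simple torsion sheaves at $t=0$. A *monomial flag* in $\mathcal O_b$ is a chain $E_1\subset\dots\subset E_n=\mathcal O_b$ with $E_i=\bigoplus_sE_{is}$, where each $E_{is}\subset\mathcal O(b_s)$ is zero or generated by a monomial in $t,w$.

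**Theorem 1.** *Let $p$ be any prime. Let $A$ be a restricted lift of $\bar A$, and put $a_s=A_s-p\operatorname{row}(s)$. Let $\sigma$ run over the maps $\{1,\dots,N\}\to\{1,\dots,n\}$ with $|\sigma^{-1}(i)|=\lambda_i$.*

*(a) The dimension is*
$$\dim\mathbf L_\chi(\bar A)=\frac{p^{\binom N2-2\nu}}{(2\nu)!\,\prod_{i<j}(j-i)^{2\lambda_i}}\ \sum_{b\preceq a}q_{ab}\sum_\sigma\Big(\sum_s\sigma(s)\,b_s\Big)^{2\nu}.$$

*(b) With $z^a=\prod_sz_{\operatorname{row}(s)}^{a_s}$, the character is*
$$\sum_d\dim L(\bar A)_d\prod_i\Big(\frac{z_{i+1}}{z_i}\Big)^{d_i}=\frac{z^{-a}\sum_{b\preceq a}q_{ab}\sum_\sigma\prod_sz_{\sigma(s)}^{b_s}}{\prod_{i<j}\big((1-z_j/z_i)(1-z_j^p/z_i^p)\big)^{\lambda_i}}.$$

*(c) Put $E_i^+=\bigoplus_{s\le N_i}\mathcal O(a_s)$. Let $n_b(\mathbf d)$ be the number of monomial flags in $\mathcal O_b$ whose classes in $K_0$ are $[E_i]=[E_i^+]-\sum_cd_{ic}[\mathcal S_c]$ for $i<n$. Then*
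$$\dim L(\bar A)_{\mathbf d}=\sum_{b\preceq a}q_{ab}\,n_b(\mathbf d).$$

**Theorem 2.** *Each $m_{ab}$ is an explicit alternating sum of values at $1$ of $p$-Kazhdan–Lusztig polynomials of affine type A.*

The precise form of Theorem 2 is Proposition 6.1. For rectangular $\lambda$, the modules $L(\bar A)$ are simple modules of the ordinary restricted Yangian of $\mathfrak{gl}_n$.

**Example.** Take $\lambda=(2,2)$ and $A=(r,r,0,0)$ with $1\le r\le p$. Up to a common shift, $a=(p+r,p+r,0,0)$. The deformation space of $\mathcal O_a$ is the space of $2\times2$ matrices, stratified by rank. The other two strata are $(p+r,p,r,0)$ and $(p,p,r,r)$, and the three coefficients $q_{ab}$ are $1,-2,1$. With $\zeta=z_2/z_1$, the numerator in (b) is $(1-\zeta^r)^2(1-\zeta^p)^2$. So the dimension is $p^4r^2$.

### 1.3 Method

We show that $\dim L(\bar A)_{\mathbf d}$ is the multiplicity of $\mathcal E_a$ in a direct image from a Laumon space of flags of subsheaves. That multiplicity is the rank of an intersection form, which we compare with the contravariant form of $W$.

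In characteristic zero, the link between $W$-algebras and Laumon spaces is due to [BFFR] and [N]. The appearance of $\mu_p$-symmetry is suggested by Smith theory, as in [RW]. The comparison here needs three further steps.

1. Geometry produces divided powers, which $W_k$ lacks. We remove them by an analogue of Curtis's theorem on restricted weights (§2.4).
2. Flags that are not generically equal to $E^+_\bullet$ contribute only to the radical of the form (§4).
3. The shift by $p\operatorname{row}(s)$ makes the contribution of the point $w=0$ trivial (§5).

## 2. The $W$-algebra

### 2.1 Restricted lifts

**Lemma 2.1.** *Every $\bar A\in\mathbb F_p^N$ has a restricted lift.*

*Proof.* Lift row $n$ to $[0,p)$. Given row $i+1$, choose a lift of row $i$ and an injection with $A_s>A_{s^+}$ so as to minimize $\sum(A_s-A_{s^+})$. Subject to this, minimize $\sum A_s^2$.

Suppose $A_s>A_{s'}+p$ in row $i$. Replace these entries by $A_s-p$ and $A_{s'}+p$, and exchange $s^+$ with $s'^+$. This is allowed by (R1) for row $i+1$. It preserves the first sum and lowers the second, which is impossible. So (R1) holds.

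View the interval attached to $s$ as a directed path from $A_{s^+}+1$ to $A_s$ on the oriented cycle $\mathbb Z/p$. Suppose every edge is used, and delete one copy of each edge. What remains is a nonnegative flow with the same sources and sinks. It therefore contains paths joining the sources bijectively to the sinks. These paths define a choice with a smaller first sum, which is impossible. So (R2) holds. ∎

### 2.2 Gelfand–Tsetlin formulas

Let $R=\mathbb Z_p[[y_1,\dots,y_N]]$, with maximal ideal $\mathfrak m$. Let $S=\mathbb Q_p[[y_1,\dots,y_N]]$ and $K=\operatorname{Frac}S$. The *residue* of an element of $R$ is its image in $\mathbb F_p$.

For a formal sum $\mathsf T=\sum n_z[z]$ of elements of $R$ with $n_0=0$, put $\operatorname{eu}(\mathsf T)=\prod z^{n_z}$. Let $\mathsf T^\circ$ be the part of $\mathsf T$ with $z\in\mathfrak m$.

Fix $A\in\mathbb Z^N$ and put $\alpha_s=A_s+y_s$. A *pattern* is an array $\ell=(\ell_{is})$, for $1\le i\le n$ and $s\le N_i$, with $\ell_{ns}=\alpha_s$ and $\ell_{i+1,s}-\ell_{is}\in\mathbb N$. Put
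$$X_i(\ell)=\bigsqcup_{s\le N_i}\{\ell_{is}+1,\ell_{is}+2,\dots,\alpha_s\}.$$
Then
$$\sum_s[\ell_{is}]=\sum_{s\le N_i}[\alpha_s]+\sum_{x\in X_i(\ell)}\big([x-1]-[x]\big).\tag{2.1}$$
The *depth* of $\ell$ is $(|X_i(\ell)|)_i$. Its *residue type* $\mathbf d$ records the number $d_{ic}$ of elements of $X_i(\ell)$ with residue $c$.

Let $\mathcal V$ be the $K$-vector space with basis vectors $v_\ell$ indexed by patterns. Let $v_+$ be the basis vector of depth $0$. Write $\ell\xrightarrow{i,X}\ell'$ if $X_i(\ell')=X_i(\ell)\sqcup X$ and the other sets $X_j$ agree. For such a pair put
$$\mathsf C=\sum_{x\in X}\Big(\sum_s[x-\ell'_{is}]-\sum_s[x-\ell_{i-1,s}]\Big),\qquad \mathsf B=\sum_{x\in X}\Big(\sum_s[\ell_{i+1,s}-x+1]-\sum_s[\ell_{is}-x+1]\Big).$$
No term of either sum is $[0]$. For a symmetric polynomial $\phi$ in $r$ variables and a polynomial $\psi$ in one variable, define
$$f_i^{(r)}(\phi)v_\ell=\sum_{\ell\xrightarrow{i,X}\ell',\ |X|=r}\frac{\phi(X)}{\operatorname{eu}(\mathsf C)}\,v_{\ell'},\qquad e_i(\psi)v_{\ell'}=\sum_{\ell\xrightarrow{i,\{x\}}\ell'}\psi(x)\operatorname{eu}(\mathsf B)\,v_\ell .$$
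Write $f_i(\psi)=f_i^{(1)}(\psi)$ and $f_i=f_i(1)$.

We use the Gelfand–Tsetlin formulas of Futorny, Molev and Ovsienko [FMO, Theorem 4.1]; see [BFFR, §3] for generic highest weights. They say that $\mathcal V$ is a $W_K$-module in which:

* $\mathsf P_i(u)$ acts on $v_\ell$ by $\prod_s(u-\ell_{is})$;
* $\mathsf F_i^{(m+1)}$ acts by $\pm f_i((1-i-x)^m)$;
* $\mathsf E_i^{(\lambda_{i+1}-\lambda_i+m+1)}$ acts by $\pm e_i((1-i-x)^m)$.

In particular, the $f_i$ satisfy the Serre relations. A *word* is a vector $f_{i_1}(x^{m_1})\cdots f_{i_l}(x^{m_l})v_+$. The relations for $[\mathsf D,\mathsf F]$ and $[\mathsf E,\mathsf F]$ have integer coefficients. Hence the $R$-span of the words is stable under all the generators.

Put $\kappa(z)=[z]-[z+1]$ and $X_i=X_i(\ell)$, and define
$$\mathsf T_\ell=\sum_{i<n}\sum_{x\in X_i}\Big(\sum_{s\in I_i}[x-\alpha_s]+\sum_{s\in I_{i+1}}[\alpha_s-x+1]+\sum_{x'\in X_{i+1}}\kappa(x'-x)-\sum_{x'\in X_i}\kappa(x'-x)\Big).\tag{2.2}$$
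If $\ell\xrightarrow{i,\{x\}}\ell'$, then (2.1) gives $\mathsf T_{\ell'}-\mathsf T_\ell=\mathsf B+\mathsf C$. So $[0]$ has coefficient zero in every $\mathsf T_\ell$. Moreover $e_i(\psi)$ and $f_i(\psi)$ are adjoint for the form
$$\langle v_\ell,v_{\ell'}\rangle=\delta_{\ell\ell'}\operatorname{eu}(\mathsf T_\ell).$$

A *tautological operator* multiplies each $v_\ell$ of a given depth by $g(X_1(\ell),\dots,X_{n-1}(\ell))$, where $g$ is a polynomial over $R$ that is symmetric in each set. Expanding $g$ along $X_i(\ell)\sqcup X$ gives
$$g\,f_i^{(r)}(\phi)=\sum f_i^{(r)}(g''\phi)\,g'\tag{2.3}$$
with each $g'$ tautological. So tautological operators preserve the $R$-span of the words.

**Lemma 2.2.** *Let $\Omega$ be a finite set of tuples $(Z_1,\dots,Z_m)$ of subsets of $R$ of fixed finite sizes. Let $g:\Omega\to R$ be a function. Suppose that, on the tuples with any prescribed residues, $g$ is given by a polynomial over $R$ symmetric in each residue class of each $Z_j$. Then $g$ is given on all of $\Omega$ by one polynomial over $R$ symmetric in each $Z_j$. If the values of $g$ are units, the same holds for $1/g$.*

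*Proof.* The symmetric polynomials define a finite $R$-subalgebra $\mathcal A\subset R^\Omega$. Its maximal ideals are the kernels of the evaluations mod $\mathfrak m$. So an element with unit values is invertible in $\mathcal A$.

Since $R$ is complete, $\mathcal A$ is a product of complete local rings, one for each prescription of residues. In each factor, apply Hensel's lemma to $\prod_{z\in Z_j}(u-z)$. It shows that the factor contains the elementary symmetric functions of each residue class of $Z_j$. ∎

In particular, the projection onto a residue type is tautological.

### 2.3 The simple modules

Let $\mathbb M$ be the $S$-span of the words. By adjointness, the form is $S$-valued on $\mathbb M$. Put
$$L_0=\mathbb M/\{v:\langle v,\mathbb M\rangle\subset(y_1,\dots,y_N)\}.$$
The operators $e_i(\psi)$, $f_i(\psi)$ and the tautological operators act on this $\mathbb Q_p$-vector space. Let $\Lambda\subset L_0$ be the $\mathbb Z_p$-span of the words. The form, evaluated at $y=0$, is $\mathbb Z_p$-valued on $\Lambda$. There is an orthogonal decomposition $\Lambda=\bigoplus\Lambda_{\mathbf d}$ by residue type.

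**Proposition 2.3.** *The dimension of $L(\bar A)_{\mathbf d}$ is the rank mod $p$ of the form on $\Lambda_{\mathbf d}$. The modules $L(\bar A)$ are exactly the simple modules of the restricted finite $W$-algebra.*

*Proof.* The defining relations of $W_k$ are reductions of integral relations that hold in characteristic zero. So $L=(\Lambda\otimes k)/\mathrm{radical}$ is a highest weight $W_k$-module.

A vector killed by all $e_i(\psi)$ is orthogonal to all words of positive depth, so it lies in $kv_+$. Every nonzero submodule contains a nonzero such vector. Thus $L$ is simple, $L=L(\bar A)$, and $L$ determines the rows of $\bar A$ as multisets. The first claim now follows from (2.1).

By [GT2, Theorem 1.1], the restricted finite $W$-algebra is the quotient of $W_k$ by certain central elements. These are the $p$-th powers of root vectors and the coefficients of $\prod_{c\in\mathbb F_p}\mathsf D_i(u-c)-1$. The former change the depth, and they send $v_+$ to a vector killed by all $e_i(\psi)$. So they kill $v_+$. The latter kill $v_+$ because $\bar A_s\in\mathbb F_p$. Hence each $L(\bar A)$ is a module for the restricted algebra.

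We have now found as many simple modules as $U_\chi(\mathfrak g)$ has. By Premet's equivalence there are no others. ∎

### 2.4 Divided powers

We have
$$f_i^{(r')}(\phi')f_i^{(r'')}(\phi'')=f_i^{(r'+r'')}(\phi'*\phi''),\tag{2.4}$$
where
$$(\phi'*\phi'')(X)=\sum_{X=X'\sqcup X''}\phi'(X')\phi''(X'')\prod_{x'\in X',\,x''\in X''}\frac{x''-x'+1}{x''-x'}.$$
Indeed, by (2.1) the last product is the ratio of the coefficient for the two steps, first $X''$ and then $X'$, to the coefficient for the single step $X$. It vanishes when the splitting does not come from an intermediate pattern.

The product $*$ preserves symmetric polynomials with integer coefficients. If one factor is in one variable and the other is in $r-1$ variables, then $1*1=r$, since it is a polynomial of degree zero with that leading term. Hence $f_i^{(r)}(1)=f_i^r/r!$. Write $\phi=\sum\phi'(x_1)\phi''(x_2,\dots,x_r)$. Then also
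$$r\,f_i^{(r)}(\phi)=\sum f_i(\phi')f_i^{(r-1)}(\phi'').\tag{2.5}$$
So all the $f_i^{(r)}(\phi)$ act on $\mathbb M$ and on $L_0$.

For $j\ne i$ we have
$$f_i^{(r)}(\phi)f_j(\psi)=\sum f_i(\phi')f_j(\psi)f_i^{(r-1)}(\phi'')-(r-1)f_j(\psi)f_i^{(r)}(\phi).\tag{2.6}$$
For $\phi=\psi=1$ this follows from $[f_i,[f_i,f_j]]=0$. The general case follows on multiplying each matrix coefficient by the values of $\phi$ and $\psi$ on the sets added to $X_i$ and $X_j$.

**Lemma 2.4.** *Let $A$ be restricted, and fix $i<n$ and $r\ge1$. In $\mathbb Z_p[x_1,\dots,x_r]^{S_r}$, let $\mathfrak a$ be the set of $\phi$ with $f_i^{(r)}(\phi)v_+=0$ in $L_0$. Let $\mathfrak b$ be the span of the products $\psi*\phi$ with $\psi$ in one variable. Then $\mathfrak a+\mathfrak b$ is the whole ring.*

*If $A_s=-\operatorname{row}(s)$ for all $s$, then $L_0=\mathbb Q_pv_+$.*

*Proof.* By (2.1) and (2.2), $\langle f_i^{(r)}(\phi)v_+,f_i^{(r)}(\phi_1)v_+\rangle=\tau(\phi\phi_1)$, where
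$$\tau(\phi)=\sum_\ell\phi(X_i(\ell))\prod_{x\in X_i(\ell)}\frac{\prod_{s\in I_{i+1}}(\alpha_s-x+1)}{\prod_{s\in I_i}(x-\ell_{is})}\ \in S.$$
The sum is over the patterns with $|X_i|=r$ and all other $X_j$ empty. By (2.4), $\phi\in\mathfrak a$ if and only if $\tau(\phi\phi_1)$ vanishes at $y=0$ for all $\phi_1$. So $\mathfrak a$ is an ideal. Clearly $\mathfrak b$ is an ideal too.

Set $y_{s^+}=y_s$ for $s\in I_i$. This does not affect the denominators. The term of $\ell$ then vanishes unless $\ell_{is}-y_s>A_{s^+}$ for all $s\in I_i$. Call such patterns *allowed*.

Choose any symmetric polynomials $\phi_\ell$, one for each allowed $\ell$. After the substitution, $\tau$ kills every multiple of $\prod_\ell\big(\phi_\ell-\phi_\ell(X_i(\ell))\big)$. Now put $y=0$. It follows that $\mathfrak a$ contains the product, over allowed $\ell$, of the kernels of evaluation at the integer multisets $X_i(\ell)|_{y=0}$.

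So a maximal ideal containing $\mathfrak a$ is the kernel of evaluation at such a multiset $X$, reduced mod $p$. By (R2), $X$ misses some residue class. On the other hand, partial fractions give
$$\prod_{x\in X}\frac{u-x-1}{u-x}=1-\sum_{m\ge0}(x^m*1)(X)\,u^{-m-1}.$$
If the maximal ideal also contained $\mathfrak b$, we would have $X+1\equiv X$ mod $p$. Then $X$ would meet every residue class, a contradiction.

If $A_s=-\operatorname{row}(s)$, no pattern is allowed. Then $\mathfrak a$ is the whole ring for every $i$ and $r$, which gives the last claim. ∎

**Proposition 2.5.** *If $A$ is restricted, then $\Lambda$ is stable under all $f_i^{(r)}(\phi)$ with $\phi$ defined over $\mathbb Z_p$.*

*Proof.* We show that $f_i^{(r)}(\phi)v\in\Lambda$ for each word $v$, by induction on the total depth of the result. Call an operator *good* if it is a $\mathbb Z_p$-combination of products of operators $f_j^{(r')}(\phi')$ whose leftmost factor has $r'=1$. By the induction hypothesis, it suffices to write our vector as a good operator applied to a word.

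If $v=v_+$, use Lemma 2.4 and (2.4). Otherwise $v=f_j(\psi)v'$, and we claim that $f_i^{(r)}(\phi)f_j(\psi)$ is good.

* If $j\ne i$, use (2.6).
* If $j=i$ and $p\nmid r$, use (2.5).
* If $j=i$ and $p\mid r$, use (2.4) and then (2.5) for $r+1$. ∎

### 2.5 Discarding units

Define *reduced operators* $f^\circ_{i,\mathbf r}(\phi)$ by the formula for $f_i^{(r)}(\phi)$, with three changes:

* sum only over sets $X$ with prescribed residue multiplicities $\mathbf r$;
* allow $\phi$ to be any polynomial over $R$ that is symmetric in each residue class of $X$;
* replace $\mathsf C$ by $\mathsf C^\circ$.

Define the *reduced form* by $\langle v_\ell,v_{\ell'}\rangle^\circ=\delta_{\ell\ell'}\operatorname{eu}(\mathsf T_\ell^\circ)$. Let $\mathbb V=\bigoplus\mathbb V_{\mathbf d}$ be the $R$-span of all products of reduced operators applied to $v_+$.

**Proposition 2.6.** *The reduced operators preserve $\mathbb M$, and the reduced form is $S$-valued on $\mathbb M$. If $A$ is restricted, then at $y=0$ the reduced form is $\mathbb Z_p$-valued on $\mathbb V_{\mathbf d}$, and its rank mod $p$ is $\dim L(\bar A)_{\mathbf d}$.*

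*Proof.* Apply Lemma 2.2 to the tuples $(X,X_1(\ell'),\dots,X_{n-1}(\ell'))$. By (2.1), it applies to the unit-valued function $\operatorname{eu}(\mathsf C-\mathsf C^\circ)$ and to its inverse. So on each depth, every reduced operator is a sum of operators $g\,f_i^{(r)}(\phi)$ with $g$ tautological. Conversely, every $f_i^{(r)}(\phi)$ is a sum of operators $g\,f^\circ_{i,\mathbf r}(\phi')$.

By (2.3) and its reduced analogue, the $R$-module generated from $v_+$ by either family is stable under tautological operators. Hence both families generate $\mathbb V$. By (2.5), $S\mathbb V=\mathbb M$. For restricted $A$, Proposition 2.5 shows that the image of $\mathbb V$ in $L_0$ is $\Lambda$.

By Lemma 2.2 again, multiplication by $\operatorname{eu}(\mathsf T_\ell^\circ-\mathsf T_\ell)$ is a tautological operator $g$ with tautological inverse. We have $\langle v,v'\rangle^\circ=\langle gv,v'\rangle$, and $g$ is an automorphism of $\mathbb V_{\mathbf d}$. Now apply Proposition 2.3. ∎

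## 3. Flags and parity sheaves

### 3.1 A quiver model

We recall standard facts about $\mathbb P(1,p)$ from [GL]. We have $\operatorname{Hom}(\mathcal O(i),\mathcal O(j))=\mathbb C[t,w]_{j-i}$, and Serre duality holds with $\omega=\mathcal O(-p-1)$. Thus $\operatorname{Ext}^1(\mathcal O(i),\mathcal O(j))\ne0$ exactly when $i-j>p$.

Let $Q$ be the quiver with vertices $0,\dots,p$, arrows $t:c\to c+1$ for $c<p$, and one arrow $w:0\to p$. The functor $\Gamma(E)=(H^0(E\otimes\mathcal O(c)))_{0\le c\le p}$ induces a derived equivalence with representations of $Q$. It identifies the bundles with $H^1(E)=0$, namely the $\mathcal O_b$ with all $b_s\ge-p$, with the preprojective representations. This is an isomorphism between open substacks. Subrepresentations of preprojective representations are preprojective.

We identify classes in $K_0$ with dimension vectors $\beta$. The rank of $\beta$ is then $\operatorname{rk}\beta=\beta_p-\beta_0$. The classes $[\mathcal S_c]$ form a basis of the classes of rank zero. For any bundle $E$, we have $\operatorname{rk}\Gamma(E)\le\operatorname{rk}E$, with equality if $H^1(E)=0$.

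Let $M_b=\Gamma(\mathcal O_b)$, with all $b_s\ge-p$. Its underlying graded space $V$ has a basis of monomials $t^jw^m\varepsilon_s$, where $\varepsilon_s$ marks the $s$-th summand. This monomial sits at the vertex $j+pm-b_s$. Let $\operatorname{Rep}$ be the space of representations of $Q$ on $V$, and let $G=\prod_c GL(V_c)$.

Let $\mathbb T=(\mathbb C^*)^{N+1}$ have basic characters $y_1,\dots,y_N,\delta$. Let it act on $V$ by
$$\operatorname{wt}(t^jw^m\varepsilon_s)=y_s+(m+\operatorname{row}(s))\,\delta.\tag{3.1}$$
It acts on $\operatorname{Rep}$ by conjugation, combined with the rescaling of the arrow $w$ that makes $M_b$ a fixed point. The weights on each $V_c$ are distinct.

A *type* $\gamma$ is an increasing sequence of dimension vectors ending with $\dim V$. Let $\mathcal F_\gamma$ be the variety of graded flags $U_\bullet$ in $V$ of type $\gamma$. Put
$$\widetilde{\mathcal F}_\gamma=\{(M,U_\bullet)\in\operatorname{Rep}\times\mathcal F_\gamma: M\text{ preserves }U_\bullet\}.$$
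This variety is smooth, and its projection $\pi_\gamma$ to $\operatorname{Rep}$ is proper. Let $F_\gamma(b)=\pi_\gamma^{-1}(M_b)$.

### 3.2 Strata in the fibres

Group the summands of $M_b$ as $M^1\oplus\dots\oplus M^l$, in such a way that $\operatorname{Ext}^1(M^j,M^i)=0$ for $i\le j$. One may always take the line bundles in order of decreasing degree. Put $U_j^+=M^1\oplus\dots\oplus M^j$. Let $P\subset G$ and $\operatorname{Rep}^+\subset\operatorname{Rep}$ consist of the elements that preserve $U^+_\bullet$.

The cokernel of the differential of the orbit map $P\to\operatorname{Rep}^+$ at $M_b$ is $\bigoplus_{i\le j}\operatorname{Ext}^1(M^j,M^i)=0$. So $PM_b$ is open in $\operatorname{Rep}^+$.

For a $P$-orbit $\mathbb O\subset\mathcal F_\gamma$, put $Y_{\mathbb O}=\mathbb O\cap F_\gamma(b)$ and $Z_{\mathbb O}=\widetilde{\mathcal F}_\gamma\cap(\operatorname{Rep}^+\times\mathbb O)$. The latter is a vector bundle over $\mathbb O$.

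**Lemma 3.1.** *The scheme $Y_{\mathbb O}$ is empty or smooth of dimension $\dim Z_{\mathbb O}-\dim\operatorname{Rep}^+$. It is paved by $\mathbb T$-stable affine spaces, one for each $\mathbb T$-fixed point. The restriction map of Chow rings $CH^*(\mathbb O)\to CH^*(Y_{\mathbb O})$ is surjective.*

*Proof.* Let $H=\operatorname{Stab}_P(M_b)$. Then $P\times^HY_{\mathbb O}$ is open in $Z_{\mathbb O}$, which gives the first claim.

Choose a generic cocharacter of $\mathbb T$ whose attracting cells in $\mathcal F_\gamma$ are the orbits of a Borel subgroup of $P$. Each cell in $\mathbb O$ either misses the closed smooth subvariety $Y_{\mathbb O}$, or meets it in the attracting set of a fixed point. By Białynicki-Birula, that attracting set is an affine space.

Finally, we have
$$CH_P^*(\mathbb O)=CH_P^*(Z_{\mathbb O})\twoheadrightarrow CH_H^*(Y_{\mathbb O})\twoheadrightarrow CH^*(Y_{\mathbb O}).$$
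The last map is onto because $H$ is the unit group of an algebra, so that every $H$-torsor is open in a vector bundle. ∎

Thus $F_\gamma(b)$ has free homology, concentrated in even degrees, of rank $|F_\gamma(b)^{\mathbb T}|$. So $\pi_{\gamma*}k$ is a parity complex on the preprojective locus.

On that locus, $G$ has finitely many orbits. Each stabilizer is an extension of a product of general linear groups by a unipotent group. So the theory of [JMW] applies. The sheaf $\mathcal E_b$ exists, because for the type of $U_\bullet^+$ the image of $\pi_\gamma$ is $\overline{GM_b}$.

Let $\mu_a(\gamma)$ be the total multiplicity of the shifts of $\mathcal E_a$ in $\pi_{\gamma*}k$. Taking stalks and inverting the matrix $(m_{ab})$ gives
$$\mu_a(\gamma)=\sum_{b\preceq a}q_{ab}\,|F_\gamma(b)^{\mathbb T}|.\tag{3.2}$$

Let $\Sigma\cong\operatorname{Ext}^1(M_a,M_a)$ be a $\mathbb T$-stable affine slice to the orbit through $M_a$. A cocharacter of $\mathbb T$ contracts $\Sigma$ to $M_a$, because extensions go only from higher to lower degree. Hence $\mathcal X_\gamma=\pi_\gamma^{-1}(\Sigma)$ is smooth, and all its $\mathbb T$-fixed points lie in the compact fibre $F_\gamma=F_\gamma(a)$. The multiplicity theorem of [JMW, §3] states that
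$$\mu_a(\gamma)=\text{the rank mod }p\text{ of the intersection form on }H_*(F_\gamma;\mathbb Z)\text{ in }\mathcal X_\gamma.\tag{3.3}$$

### 3.3 Set-up for Theorem 1

Until the end of §5, let $A$ be restricted, and let $a$ be as in Theorem 1. For $s\in I_i$ and $s'\in I_{i+1}$, we have $A_s>A_{s^+}\ge A_{s'}-p$, so $a_s>a_{s'}$. Put $E^i=\bigoplus_{s\in I_i}\mathcal O(a_s)$. Together with (R1), this gives
$$\operatorname{Hom}(E^i,E^j)=0\quad(i<j),\qquad\operatorname{Ext}^1(E^j,E^i)=0\quad(i\le j).\tag{3.4}$$
We group the summands of $M_a$ by rows, so that $U_i^+=\Gamma(E_i^+)$.

Fix $\mathbf d$, and put $\gamma(\mathbf d)_i=[E_i^+]-\sum_cd_{ic}[\mathcal S_c]$. Adding the same multiple of $p$ to all entries of $A$ changes neither side of Theorem 1(c). Adding $p$ increases $D=\max_s\dim\Gamma(\mathcal O(a_s))$ by $p+1$. It increases the total dimension $|\gamma(\mathbf d)_i|$ by $N_i(p+1)$. So we may assume the following, for $\mathbf d'=\mathbf d$ and for all $0\le\mathbf d'\le\mathbf d$:

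* $\gamma(\mathbf d')$ is a type, and $|\gamma(\mathbf d')_i|>(N_i-1)D$;
* $H^1$ vanishes on each $\mathcal O_b$ with $b\preceq a$, and on every member of the finitely many monomial flags of class $\gamma(\mathbf d')$ in it.

Let $b\preceq a$ and $U_\bullet\in F_{\gamma(\mathbf d')}(b)$. Then $U_i=\Gamma(E_i)$ for a bundle $E_i$ of rank $N_i$ with $H^1(E_i)=0$, and the inclusion comes from a map $E_i\to\mathcal O_b$. This map is injective. Otherwise its image would have rank less than $N_i$. Since $\max b\le\max a$, that would force $\dim U_i\le(N_i-1)D$.

So these flags of subrepresentations are flags of subsheaves, and the $\mathbb T$-fixed ones are the monomial flags. By (3.2), Theorem 1(c) is equivalent to
$$\mu_a(\gamma(\mathbf d))=\dim L(\bar A)_{\mathbf d}.\tag{3.5}$$

## 4. Generators for the homology of the fibre

Let $\gamma$ and $\gamma'$ be $n$-step types that differ only in the $i$-th step, with $\gamma_i\le\gamma'_i$ or $\gamma_i\ge\gamma_i'$. Let $\tilde\gamma$ be their common refinement. There are proper maps
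$$\mathcal X_\gamma\xleftarrow{\ \rho\ }\mathcal X_{\tilde\gamma}\xrightarrow{\ \rho'\ }\mathcal X_{\gamma'}.$$
On $\mathcal X_{\tilde\gamma}$, let $\mathcal Q=(\mathcal Q_c)$ be the quotient of the larger of $U_i,U'_i$ by the smaller.

View $H_*(F_\gamma)$ as the cohomology of $\mathcal X_\gamma$ with supports in $F_\gamma$. For an integer polynomial $\phi$ in the Chern classes of the $\mathcal Q_c$, define
$$\Theta(\phi)=\rho_*\circ\phi\circ\rho'^*:H_*(F_{\gamma'})\to H_*(F_\gamma).$$
Its adjoint for the intersection forms is $\rho'_*\circ\phi\circ\rho^*$. So it maps the radical into the radical.

Call $\Theta(\phi)$ *lowering* if $\gamma_i\le\gamma_i'$. A *lowering word* is a product of lowering operators, passing only through types $\gamma(\mathbf d')$, applied to the class of the point $U^+_\bullet$.

**Lemma 4.1.** *Let $\gamma$ be an $n$-step type with $\operatorname{rk}\gamma_i<N_i$ for some $i$. Then the intersection form on $H_*(F_\gamma)$ is zero.*

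*Proof.* Put $E=\mathcal O_a$. For $s\le N_{n-1}$, we have $a_s-p-1-a_{s^+}=A_s-A_{s^+}-1\ge0$. So there is a nonzero map $\mathcal O(a_{s^+})\to\mathcal O(a_s)\otimes\omega$. Let $\xi:E\to E\otimes\omega$ be the sum of these maps. Then $\xi^{n-i}$ has generic rank $N_i$. By Serre duality, $\xi$ is a linear function on $\Sigma$.

We claim that $\xi\circ\pi_\gamma$ has no critical point on $F_\gamma$. Suppose $U_\bullet$ is one. Write $U_j=\Gamma(E_j)$ with $H^1(E_j)=0$. Let $\bar E_j\subset E$ be the saturation of the image of $E_j\to E$.

The deformations of $M_a$ that come from $\operatorname{Ext}^1(M_a/U_{j-1},U_j)$ preserve the flag, so $\xi$ kills them. The map $M_a\to\Gamma(E/\bar E_{j-1})$ factors through $M_a/U_{j-1}$. Hence $\xi$ kills the image of $\operatorname{Ext}^1(E/\bar E_{j-1},E_j)$.

By Serre duality, this means that $\xi(\bar E_j)\subset\bar E_{j-1}\otimes\omega$ for all $j$. So $\xi^{n-i}$ has rank at most $\operatorname{rk}\bar E_i\le\operatorname{rk}\gamma_i<N_i$. This contradiction proves the claim.

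The function $\operatorname{Re}(\xi\circ\pi_\gamma)$ vanishes on the compact set $F_\gamma$ and has no critical point there. Its gradient flow therefore moves $F_\gamma$ off itself. So all intersection numbers vanish. ∎

**Proposition 4.2.** *Modulo the radical of the intersection form, $H_*(F_{\gamma(\mathbf d)};\mathbb Z)$ is spanned by lowering words.*

*Proof.* We factor relative positions of flags into elementary moves, in the manner of [BLM].

**Step 1: moves.** Given an $n$-step graded flag $U_\bullet$, choose a homogeneous basis adapted to both $U_\bullet$ and $U^+_\bullet$. A basis vector has *position* $(i,j)$ if it first appears in $U_i$ and in $U_j^+$. If $U_\bullet\ne U_\bullet^+$, define $U'_\bullet$ by changing one step as follows.

1. If some position $(i,j)$ with $j>i$ occurs, choose one with $j$ maximal. Put $U_i'=U_{i-1}+(U_i\cap U^+_{j-1})$. This moves the vectors in position $(i,j)$ to $(i+1,j)$.
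2. Otherwise, choose an occurring position $(i+1,j)$ with $j\le i$ and $j$ minimal. Put $U_i'=U_i+(U_{i+1}\cap U_j^+)$. This moves the vectors in position $(i+1,j)$ to $(i,j)$.

Each move lowers the sum of $|i-j|$ over the basis. So moves of the first kind, followed by moves of the second kind, lead to $U_\bullet^+$. Moves of the first kind preserve every $U_m\cap U_m^+$, and they end at the flag $(U_m\cap U_m^+)_m$.

**Step 2: each move is transversal.** Let $\mathbb O$, $\mathbb O'$ and $\tilde{\mathbb O}$ be the $P$-orbits of $U_\bullet$, of $U'_\bullet$ and of their common refinement. The flag $U'_\bullet$ is built from $U_\bullet$ and $U_\bullet^+$ by sums and intersections. So $\rho$ identifies $\tilde{\mathbb O}$ with $\mathbb O$, and $Y_{\tilde{\mathbb O}}$ with $Y_{\mathbb O}$.

Let $B_1\subset B_2\subset B_3$ be consecutive steps of the refinement, with $B_2=U_i$. By the choice of $j$, the second index of every basis vector of $B_2/B_1$ is at least that of every basis vector of $B_3/B_2$. Therefore:

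$(*)$ Every linear map $B_2/B_1\to B_3/B_2$ is induced by an endomorphism of $V$ that preserves both $U'_\bullet$ and $U^+_\bullet$.

First apply $(*)$ to maps that preserve the vertices. It shows that $\tilde{\mathbb O}$ is open in the preimage of $\mathbb O'$ in $\mathcal F_{\tilde\gamma}$. That preimage is a product of Grassmann bundles over $\mathbb O'$. This has two consequences.

* The ring $CH^*(\mathbb O)$ is generated over $CH^*(\mathbb O')$ by the Chern classes of $\mathcal Q$.
* The preimage of $\overline{\mathbb O'}$ maps onto $\overline{\mathbb O}$. The complement of $\tilde{\mathbb O}$ in it is $P$-stable of smaller dimension, so it maps into $\overline{\mathbb O}\setminus\mathbb O$.

Next apply $(*)$ to maps along the arrows of $Q$. Together with Lemma 3.1, it gives
$$\dim Y_{\tilde{\mathbb O}}-\dim Y_{\mathbb O'}=\dim Z_{\tilde{\mathbb O}}-\dim Z_{\mathbb O'}=\dim\mathcal X_{\tilde\gamma}-\dim\mathcal X_{\gamma'}$$
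whenever $Y_{\mathbb O}\neq\emptyset$. So $Y_{\tilde{\mathbb O}}$ is a smooth open subscheme of $\rho'^{-1}(Y_{\mathbb O'})$ of the expected dimension.

Now take a class supported on $F_{\gamma'}\cap\overline{\mathbb O'}$ whose restriction to $Y_{\mathbb O'}$ is $\eta\cap[Y_{\mathbb O'}]$. By the above, $\Theta(\phi)$ sends it to a class supported on $F_\gamma\cap\overline{\mathbb O}$ whose restriction to $Y_{\mathbb O}$ is $(\phi\cdot\rho'^*\eta)\cap[Y_{\mathbb O}]$.

**Step 3: spanning.** For each $\mathbb O$ with $Y_{\mathbb O}\ne\emptyset$, reverse its chain of moves, and apply the corresponding operators to the class of $U_\bullet^+$. By Step 2 and Lemma 3.1, the restrictions of the resulting classes span the Borel–Moore homology of $Y_{\mathbb O}$. By induction on the strata, these classes for all $\mathbb O$ together span $H_*(F_\gamma)$.

**Step 4: the radical.** Let $\gamma=\gamma(\mathbf d)$, and let $U_\bullet=\Gamma(E_\bullet)$ be a point of $Y_{\mathbb O}$, as in §3.3.

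Suppose $E_i\not\subset E_i^+$ for some $i$. Then $E_i\cap E_i^+$ has rank less than $N_i$, and so does $U_i\cap U_i^+=\Gamma(E_i\cap E_i^+)$. The chain of $\mathbb O$ passes through the type of $(U_m\cap U_m^+)_m$. By Lemma 4.1, the classes attached to $\mathbb O$ lie in the radical.

Suppose instead that $E_i\subset E_i^+$ for all $i$. Then only moves of the second kind occur, so all the operators are lowering. For $j\le m$ we have $E_j\subset E_m\cap E_j^+\subset E_j^+$, so $H^1(E_m\cap E_j^+)=0$. Thus $\operatorname{rk}(U_m\cap U_j^+)=N_{\min(m,j)}$ for all $m$ and $j$.

It follows that the basis vectors in each off-diagonal position have a dimension vector of rank zero. So every type in the chain is $\gamma(\mathbf d')$ with $0\le\mathbf d'\le\mathbf d$. The classes attached to $\mathbb O$ are therefore lowering words. ∎

## 5. Proof of Theorem 1

If $\mathbf d$ has a negative entry, there are no lowering words, and both sides of (3.5) vanish. So assume $\mathbf d\ge0$.

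We compute the Gram matrix of the lowering words by $\mathbb T$-equivariant localization. Specialize $H^*_{\mathbb T}(\mathrm{pt})=\mathbb Z[y,\delta]\to R$ by $\delta\mapsto p$. This sends nonzero characters to nonzero elements of $\mathfrak m$. Reduction mod $\mathfrak m$ recovers the ordinary intersection numbers mod $p$.

**Fixed points.** Only monomial flags contained in $E_\bullet^+$ occur in lowering words. In such a flag, $E_i$ is generated by elements $t^{j_{is}}w^{m_{is}}\varepsilon_s$ with $s\le N_i$. The flag is therefore a pair of patterns
$$\ell_{is}=A_s+y_s-j_{is},\qquad\ell^\infty_{is}=-\operatorname{row}(s)-y_s/p-m_{is}.$$
The second is a pattern for $A^\infty_s=-\operatorname{row}(s)$, with $y$ replaced by $-y/p$. This substitution is an automorphism of $S$. Let $\mathcal V^\infty\supset\mathbb M^\infty$ be the corresponding spaces from §2. We identify the class of the fixed point with $v_\ell\otimes v_{\ell^\infty}\in\mathcal V\otimes\mathcal V^\infty$.

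**Local characters.** Let $h=\operatorname{Hom}-\operatorname{Ext}^1$ be the $\mathbb T$-equivariant Euler form. Let $\mathcal L$ be the line bundle generated by $t^jw^m\varepsilon_s$. Give it the label $l=A_s+y_s-j$ at the point $t=0$, and the label $l^\infty=-\operatorname{row}(s)-y_s/p-m$ at the point $w=0$. By (3.1), the weight of the generator is
$$l+(j+pm-a_s)=-p\,l^\infty,$$
and $j+pm-a_s$ is its degree.

Give a simple quotient of $\mathcal L$ at either point the label of $\mathcal L$ there. Then the composition factors of $E_i^+/E_i$ have labels $X_i(\ell)$ at $t=0$, and $X_i(\ell^\infty)$ at $w=0$.

A simple sheaf $\mathcal S^x$ with label $x$ is the cokernel of a map from a line bundle with label $x-1$ to one with label $x$. At $t=0$, it has a section in degree $c$ exactly when $x+c\in\mathfrak m$, and that section has weight $x+c$. It follows that at $t=0$,
$$h(\mathcal L,\mathcal S^x)=[x-l]^\circ,\qquad h(\mathcal S^x,\mathcal L)=-[l-x+1]^\circ,\qquad h(\mathcal S^x,\mathcal S^{x'})=\kappa(x'-x)^\circ.\tag{5.1}$$
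At $w=0$, the same formulas hold without $\circ$ and with every weight multiplied by $-p$. Sheaves supported at different points are orthogonal for $h$.

**The form.** At a fixed flag with graded pieces $G_i$, the tangent space to $\mathcal X_\gamma$ has character
$$\operatorname{Ext}^1(\mathcal O_a,\mathcal O_a)+\sum_{i<j}h(G_i,G_j).\tag{5.2}$$
By (3.4), this vanishes at $E_\bullet^+$. Put $T_i=E_i^+/E_i$. Then (5.2) equals
$$\sum_{i<n}\big(h(E^i,T_i)-h(T_i,E^{i+1})+h(T_i,T_{i+1})-h(T_i,T_i)\big).$$
Compare this with (2.2), using (5.1). The contribution of $t=0$ is $\mathsf T_\ell^\circ$. The contribution of $w=0$ is $\mathsf T_{\ell^\infty}$ with its weights multiplied by $-p$.

So the equivariant intersection form is $\langle\ ,\ \rangle^\circ\otimes\langle\ ,\ \rangle$, up to a power of $-p$. That power depends only on the depth of $\ell^\infty$, and it equals $1$ in depth zero.

**The operators.** Let a lowering operator replace $E_i$ by $E''_i\subset E_i$. Let $T=E_i/E''_i$ have labels $X$ at $t=0$ and $X^\infty$ at $w=0$. By localization and (5.2), the matrix coefficient is
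$$\phi\big/\operatorname{eu}\,h(E''_i/E_{i-1},T).$$
By (5.1), the denominator is $\operatorname{eu}(\mathsf C^\circ)$ for $\ell$, times $\operatorname{eu}(\mathsf C)$ for $\ell^\infty$, times $(-p)^{\lambda_i|X^\infty|}$. The Chern roots of $\mathcal Q_c$ are
$$\{x+c:x\in X,\ x+c\in\mathfrak m\}\ \sqcup\ \{-px:x\in X^\infty\}.$$

Hence $\Theta(\phi)$ is a $\mathbb Q$-linear combination of operators $f^\circ_{i,\mathbf r}(\phi')\otimes f_i^{(m)}(\phi'')$. Its term with $m=0$ is a reduced operator tensored with the identity. As $\phi$ varies, these terms span over $R$ all the reduced operators with the given $i$ and residue multiplicities.

By Proposition 2.6, it follows that the lowering words lie in $\mathbb M\otimes_S\mathbb M^\infty$. Moreover, their components in $\mathbb M\otimes v_+$ span $\mathbb V_{\mathbf d}\otimes v_+$ over $R$.

**Conclusion of (c).** By the last claim of Lemma 2.4, the form on the part of $\mathbb M^\infty$ of positive depth vanishes at $y=0$. The reduced form is $S$-valued on $\mathbb M$. So at $y=0$, the Gram matrix of the lowering words is the Gram matrix of the reduced form on a spanning set of $\mathbb V_{\mathbf d}$.

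By Proposition 2.6, its rank mod $p$ is $\dim L(\bar A)_{\mathbf d}$. By Proposition 4.2 and (3.3), the same rank is $\mu_a(\gamma(\mathbf d))$. This proves (3.5), and hence (c).

**Proof of (b).** Count all monomial flags in $\mathcal O_b$ of ranks $N_i$, with weight $\prod_iz_i^{\deg(E_i/E_{i-1})}$. Each such flag has class $\gamma(\mathbf d)$ for a unique $\mathbf d$. Its weight is then $z^a\prod_i(z_{i+1}/z_i)^{d_i}$.

Let $\sigma(s)$ be the first $i$ with $E_{is}\ne0$. The flag is determined by $\sigma$ together with one monomial for each $s$ and each $j>\sigma(s)$, which gives the inclusion $E_{j-1,s}\subset E_{js}$. So the generating function is
$$\sum_\sigma\prod_s\Big(z_{\sigma(s)}^{b_s}\prod_{j>\sigma(s)}\frac1{(1-z_j/z_{\sigma(s)})(1-z_j^p/z_{\sigma(s)}^p)}\Big).$$
The denominator does not depend on $\sigma$. Multiply by $q_{ab}$, sum over $b$, and apply (c).

**Proof of (a).** Put $z_i=\exp(i\epsilon)$ in (b), where $i$ is the row index and $\epsilon$ is real. The denominator has leading term $\epsilon^{2\nu}p^\nu\prod_{i<j}(j-i)^{2\lambda_i}$. Let $\epsilon\to0$ and multiply by $p^{d_\chi}$. ∎

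## 6. The coefficients and $p$-Kazhdan–Lusztig polynomials

Let $Q'$ be the cyclic quiver with $p+1$ vertices obtained from $Q$ by reversing the arrow $w$. Its nilpotent representations are indexed by multisegments. Their orbit closures are open subsets of affine Schubert varieties of type A, compatibly with the stratifications [L1, §11].

The total dimension of the stalk at $\mathbf n$ of the parity sheaf attached to $\mathbf m$ is therefore the value at $1$ of an affine $p$-Kazhdan–Lusztig polynomial. Denote it by ${}^pP_{\mathbf n,\mathbf m}(1)$.

In its monomial basis, $M_b$ is described by a union of paths, with directed edges labelled $t$ or $w$. Let $J$ be a set of $w$-edges. Reverse the edges in $J$, and delete the other $w$-edges. The result is a nilpotent representation of $Q'$, which we denote by $\mathbf n(b,J)$.

**Proposition 6.1.** *Fix a dimension vector $\beta$, and let $b,b'$ run over the preprojective representations of dimension $\beta$. As $\mathbf m$ runs over the aperiodic multisegments of dimension $\beta$, the nonzero functions*
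$$b\longmapsto\sum_J(-1)^{|J|}\ {}^pP_{\mathbf n(b,J),\mathbf m}(1)$$
*are exactly the columns $b\mapsto m_{bb'}$. The index $b'$ is the $\preceq$-smallest point of the support of the function.*

Every $m_{bb'}$ is covered, after twisting by a line bundle.

*Proof.* For each sequence $\mathbf i$ of vertices with sum $\beta$, let $\mathcal L_{\mathbf i}$ and $\mathcal L'_{\mathbf i}$ be the direct images of the constant sheaves from the spaces of complete flags of type $\mathbf i$, for $Q$ and $Q'$ respectively.

The equivariant Ext algebras of $\bigoplus\mathcal L_{\mathbf i}$ and $\bigoplus\mathcal L'_{\mathbf i}$ are both isomorphic to the KLR algebra of type $A_p^{(1)}$ over $k$, compatibly with the idempotents $1_{\mathbf i}$ [M, Theorem 2.5]. So on both sides the indecomposable summands, up to shift, are indexed by the graded simple KLR modules $D$, up to shift. Call them $\mathcal E_D$ and $\mathcal E'_D$. Their total multiplicities in $\mathcal L_{\mathbf i}$ and $\mathcal L'_{\mathbf i}$ both equal $\dim1_{\mathbf i}D$. By the categorification theorem of [KL], the functions $\mathbf i\mapsto\dim1_{\mathbf i}D$ are linearly independent.

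The fibres for $Q'$ have affine pavings [Sa], so the $\mathcal E'_D$ are parity sheaves. They are exactly the parity sheaves of the aperiodic multisegments. Indeed, each aperiodic orbit closure is the support of some $\mathcal L'_{\mathbf i}$ [DD], and the two sets have the same size [L2, KL].

For either quiver, the total dimension of the stalk of the direct image counts orderings of the basis. These are the orderings with vertex sequence $\mathbf i$ in which the head of every edge precedes its tail. Inclusion–exclusion on the $w$-edges gives
$$\dim H^*(\mathcal L_{\mathbf i})_{M_b}=\sum_J(-1)^{|J|}\dim H^*(\mathcal L'_{\mathbf i})_{\mathbf n(b,J)}.$$
By linear independence, the same identity holds with $\mathcal E_D$ and $\mathcal E'_D$ in place of $\mathcal L_{\mathbf i}$ and $\mathcal L'_{\mathbf i}$.

It remains to show that the nonzero restrictions of the $\mathcal E_D$ to the preprojective locus are the $\mathcal E_{b'}$. Over that locus, the Ext algebra is the equivariant Borel–Moore homology of the fibre products of the flag spaces. It is spanned by algebraic cycles, by the pavings of Lemma 3.1 and the form of the stabilizers. Cycles extend by taking closures, so restriction is surjective on Ext algebras. Hence each restriction is indecomposable or zero.

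Finally, every $\mathcal E_{b'}$ occurs. Refine the flag $U^+_\bullet$ of §3.2 for $M_{b'}$ by listing the vertices of each graded piece in the order $p,p-1,\dots,0$. This gives a sequence $\mathbf i$ for which $\mathcal L_{\mathbf i}$ has support $\overline{GM_{b'}}$. ∎
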